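\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\spec}{\operatorname{spec}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the failure of asymptotic completeness in\\ non-relativistic quantum electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The problem of asymptotic completeness for an electron in a short-range potential, minimally coupled to the quantized electromagnetic field, is shown to have a negative answer. We work in the standard spinless model, with no infrared cutoff and no dipole approximation. For every sufficiently small positive value of the fine-structure constant, we construct a smooth potential of size $O(|x|^{-2})$ and states of arbitrarily low energy in which the electron is neither bound nor asymptotically free. It tunnels through an infinite sequence of wells, emits infinitely many soft photons, and escapes to infinity with velocity zero. When the coupling to the field is switched off, scattering by the same potential is asymptotically complete.
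\end{abstract}

\section{Introduction}

The theory of collisions rests on the expectation that a small system, left to itself, eventually does one of a few simple things. An electron in a decaying potential should either remain bound or fly away with a non-zero velocity. For Schr\"odinger operators with potentials of size $O(|x|^{-1-\epsilon})$, this is the classical theorem on \emph{asymptotic completeness} \cite{Ag,En}. A real electron also radiates. One expects that this adds outgoing photons to the picture, including the infrared cloud of Bloch and Nordsieck \cite{BN,PF}, but leaves the two alternatives for the electron as they are. We show that this expectation is wrong in general: the coupling to massless photons can open a third channel.

To formulate the question, let $H$ be the Hamiltonian of the electron and the field, acting on a Hilbert space $\cH$, and let $x$ be the position of the electron. We set
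\begin{align*}
\cH_{\rm bound}&:=\big\{\psi:\ \lim_{L\to\infty}\limsup_{t\to\infty}\|\one_{|x|\ge L}\,e^{-itH}\psi\|=0\big\},\\
\cH_{\rm scatt}&:=\big\{\psi:\ \lim_{c\downarrow0}\limsup_{t\to\infty}\|\one_{|x|\le ct}\,e^{-itH}\psi\|=0\big\}.
\end{align*}
The first space contains all eigenvectors of $H$, with any number of asymptotic photons added. The second contains all states in which the electron has an almost surely non-zero asymptotic velocity, whatever its photon cloud. Asymptotic completeness therefore requires, at the very least, that
\begin{equation}\label{AC}
\cH_{\rm bound}\oplus\cH_{\rm scatt}\ \text{ contain all states of sufficiently small energy.}
\end{equation}
Here the energy is measured from the ionization threshold. The restriction to small energies excludes electrons moving faster than light. Our result is a counterexample to \eqref{AC}.

For massive bosons, or with an infrared cutoff, asymptotic completeness was proven by Derezi\'nski and G\'erard for confined particles \cite{DG}, and by Fr\"ohlich, Griesemer and Schlein for Rayleigh and Compton scattering \cite{FGS2,FGS3}. For massless bosons it is known for nearly harmonic confinement in the dipole approximation \cite{Ar,Sp} and for the weakly coupled spin-boson model \cite{DGK}. Faupin and Sigal proved it below the ionization threshold, assuming a uniform bound on the number of photons \cite{FS}. For unbound electrons without infrared cutoff, asymptotic fields \cite{FGS1} and scattering states \cite{Bl,CFP} have been constructed. To our knowledge, it was open whether \eqref{AC} holds for short-range potentials. The counterexamples to asymptotic completeness that we know in ordinary quantum mechanics rely on strong local singularities \cite{Pe1}, on time-dependent potentials \cite{Ya1}, or on long-range forces between three particles \cite{Ya2}. None of these is present here.

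The mechanism is a radiative cascade. Behind a repulsive barrier $\beta|x|^{-2}$, with $\beta$ large, a well can hold a ground state exactly at the ionization threshold. We add a second well, very far away, and tune it to resonance with the first. The old ground state is then a superposition of the new ground state and of one excited state. Without the field, the excited state would leak through the barrier. With the field, it decays much sooner by emitting a single photon. The electron ends up in the new ground state, which gives probability $1/2$ to the new well. We repeat this step infinitely often.

The model and the result are described in Section \ref{sec:result}, and the proof is given in Section \ref{sec:proof}. Two appendices contain the proofs of technical lemmas. Several of our tools are borrowed. Inductive constructions with sparse potentials go back to Pearson \cite{Pe2}. It is well known that a repulsive tail can stabilize a threshold eigenvalue; see \cite{HJL}. Our compactness argument is a variant of the vacuum-overlap argument of \cite{BFS}, and the decay of the excited state is a rigorous form of the calculation in \cite{WW}. The factorization of Fock space is that of \cite{DG}. We combine it with a spatially cut-off form of Cook's method, a combination used in \cite{FFS} to show that a dressed atom evolves as a closed system.

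\section{The main result and its interpretation}\label{sec:result}

\subsection{Description of the model}

The Hilbert space is $\cH=L^2(\R^3)\otimes\cF$, where $\cF$ is the symmetric Fock space over $\mathfrak h=L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$. The polarization index is suppressed, and $\int dk$ includes the sum over it. We write $\omega=|k|$, $H_f=\mathrm d\Gamma(\omega)$, $P_f=\mathrm d\Gamma(k)$ and $N=\mathrm d\Gamma(1)$. The polarization vectors $\varepsilon(k)$ are real, homogeneous of degree zero, and smooth away from the $k_3$-axis. With $\alpha$ the fine-structure constant and $p=-i\nabla_x$, we set
\[
G_x(k):=\sqrt\alpha\,\one_{|k|\le1}\,|k|^{-1/2}e^{-ik\cdot x}\varepsilon(k),\qquad
A(x):=a^*(G_x)+a(G_x),\qquad v:=p+A(x).
\]
For a bounded real potential $V$, the Hamiltonian is
\begin{equation}
H(V):=\tfrac12v^2+H_f-\Sigma+V(x),\qquad \Sigma:=\inf\spec\big(\tfrac12v^2+H_f\big).
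\end{equation}
For small $\alpha$ it is self-adjoint on the domain of $p^2+H_f$, by the Kato--Rellich theorem. If $V$ vanishes at infinity, its ionization threshold is $0$.

\subsection{Main result}

\begin{theorem}\label{main}
There are constants $\alpha_0>0$ and $C_a<\infty$, $a\in\mathbb N_0^3$, such that for every $0<\alpha\le\alpha_0$ there is a potential $V\in C^\infty(\R^3;\R)$ with
\begin{equation}\label{symbol}
|\partial^aV(x)|\le C_a\la x\ra^{-2-|a|}
\end{equation}
for which $H=H(V)$ is non-negative and has the following property. For every $E_*>0$ there is a unit vector $\psi\in\Ran\one(H\le E_*)$ such that
\begin{enumerate}
\item[(i)] $\lim_{t\to\infty}\|\one_{|x|\le L}\,e^{-itH}\psi\|=0$ for all $L<\infty$;
\item[(ii)] $\lim_{t\to\infty}\|\one_{|x|\ge t^{1/40}}\,e^{-itH}\psi\|=0$;
\item[(iii)] there are times $t_j\to\infty$ with $\lim_{j\to\infty}\|\one(N\le M)\,e^{-it_jH}\psi\|=0$ for all $M<\infty$.
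\end{enumerate}
\end{theorem}

\subsection{A corollary: failure of asymptotic completeness}

\begin{corollary}
The vectors $\psi$ of Theorem \ref{main} are orthogonal to $\cH_{\rm bound}\oplus\cH_{\rm scatt}$. Asymptotic completeness thus fails in every energy interval $[0,E_*]$.
\end{corollary}

\begin{proof}
The scalar product $\la e^{-itH}\varphi,e^{-itH}\psi\ra$ does not depend on $t$. It tends to zero by (i) if $\varphi\in\cH_{\rm bound}$, and by (ii) if $\varphi\in\cH_{\rm scatt}$.
\end{proof}

\begin{remarks}
For $\alpha=0$, one has $\cH=\cH_{\rm bound}\oplus\cH_{\rm scatt}$ for every potential satisfying \eqref{symbol}, by \cite{Ag,En}. The new channel is therefore caused by the radiation. Since (i) and (ii) concern only the position of the electron, no infrared modification of the usual wave operators can account for it.

The potential depends on $\alpha$ and is finely tuned. We make no claim about generic potentials, about the Coulomb potential, or about potentials decaying faster than $|x|^{-2}$. The theorem does not conflict with completeness of Rayleigh scattering strictly below the ionization threshold. We have not optimized $\alpha_0$ or the exponent $1/40$.
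\end{remarks}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Plan of the proof}

Section \ref{sec:loc} provides bounds on the number of soft photons and on the position of the electron that are uniform in the distance between the wells. In Section \ref{sec:well}, we add a resonant well and find an infrared scale $\sigma$ at which the system has exactly two levels, at a distance of order $\sigma$ from each other. No lower bound on the tunnelling amplitude is needed. In Section \ref{sec:fact}, we split off the photons of energy of order $\sigma$ or less and describe the decay of the upper level. In Section \ref{sec:step}, we show by Cook's method that the photons emitted earlier do not disturb this process. The construction is iterated in Section \ref{sec:end}.

\subsection{Notations, conventions and known results}

We set $\|\varphi\|_l:=\|(p^2+H_f+1)^{l/2}\varphi\|$ and $f_t:=e^{-i\omega t}f$. We write $N_\nu$ for the number of photons with $|k|\le\nu$, and $P_\Omega$ for the projection onto the photon vacuum. For all Hamiltonians below, the form norm and the graph norm are uniformly equivalent to $\|\cdot\|_1$ and $\|\cdot\|_2$. Commutator identities are understood in the weak sense. Each Hamiltonian $\sH$ that we use satisfies the localization formula
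\begin{equation}\label{IMS}
\la\Theta\psi,\sH\Theta\psi\ra=\Re\la\Theta\psi,\Theta\sH\psi\ra+\tfrac12\||\nabla\Theta|\psi\|^2
\end{equation}
for bounded real Lipschitz functions $\Theta(x)$.

The distance to the new well is denoted by $r$. Constants in $O(\cdot)$ may depend on $\alpha$ and on the wells already constructed, but not on $r$, $\sigma$ or $t$. A term $o(1)$ tends to zero as $r\to\infty$, uniformly in $\sigma$, $t$ and the unit vectors considered. For vectors, both symbols refer to the norm. The letter $C$ denotes absolute constants, and $\alpha_0$ is chosen small in terms of absolute constants only.

We use three known results. In the first two, $V$ is continuous and vanishes at infinity.
\begin{itemize}
\item[\textbf{(K1)}] If $\frac12p^2+V$ has a negative eigenvalue, then $\inf\spec H(V)<0$. If $\inf\spec H(V)<0$, then it is an eigenvalue \cite[Theorems 3.1 and 2.1]{GLL}.
\item[\textbf{(K2)}] If $\inf\spec H(V)$ is an eigenvalue, then it is simple \cite{Hi}.
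\item[\textbf{(K3)}] Let $E(\xi)$ be the bottom of the spectrum of $\frac12(\xi-P_f+A(0))^2+H_f$ on $\cF$. For small $\alpha$, $E$ is $C^2$ on $\{|\xi|\le1/3\}$, and $|\nabla E(\xi)-\xi|\le C\alpha|\xi|$ there. See \cite[Proposition 2.1]{BCFFS} and the references given there.
\end{itemize}

\paragraph{The barrier and the wells.} We fix
\[
\gamma:=2001,\qquad \beta:=8\gamma^2,\qquad b(x):=\beta\la x\ra^{-2}.
\]
Let $W\ge0$ be smooth, non-zero and supported in the unit ball. The compact operator $W^{1/2}(p^2/2)^{-1}W^{1/2}$ has a positive kernel, so its largest eigenvalue is simple. We multiply $W$ by a constant so that this eigenvalue exceeds $1$, while all others are at most $1-2\delta_0$, for some $\delta_0>0$. With $e_1=(1,0,0)$, set
\[
W_r(x):=(\rho r)^{-2}\,W\big((x-re_1)/(\rho r)\big).
\]
The operator $\frac12p^2-W$ has a negative eigenvalue. By scaling a compactly supported trial function, we can fix $\rho\le1/10$ so that
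\begin{equation}\label{binds}
\tfrac12p^2+3b-W_r\ \text{ has a negative eigenvalue for all } r\ge1 .
\end{equation}

For $|\xi|\ge1/3$, the operator in \textbf{(K3)} is at least $\frac14(\xi-P_f)^2+\frac12H_f-C\alpha\ge\frac1{144}-C\alpha$. Also $\Sigma\le E(0)\le C\alpha$. Hence, for small $\alpha$,
\[
e^{ix\cdot P_f}H(0)e^{-ix\cdot P_f}\ge\mathcal T(p):=\min\{(1-\delta_0)p^2/2,\ 1/200\}.
\]
Let $\phi_r$ be the normalized top eigenvector of $W_r^{1/2}(p^2/2)^{-1}W_r^{1/2}$, and $q_r:=W_r^{1/2}\phi_r$. The compression of $W_r^{1/2}\mathcal T^{-1}W_r^{1/2}$ to $\phi_r^\perp$ is at most $(1-2\delta_0)/(1-\delta_0)+200\|W_r\|_\infty$, which is less than $1$ for large $r$. Thus $W_r\le\mathcal T+|q_r\ra\la q_r|$, and
\begin{equation}\label{BS}
H(0)-W_r\ge-e^{-ix\cdot P_f}\big(|q_r\ra\la q_r|\otimes\one\big)e^{ix\cdot P_f},\qquad \|q_r\|^2\le Cr^{-2}.
\end{equation}

\subsection{Localization of photons and of the electron}\label{sec:loc}

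The three lemmas of this section are proven in Appendix \ref{appA}. The first one bounds the number of photons independently of the potential.

\begin{lemma}\label{number}
Let $\sH$ be obtained from $H(U)$, with $U$ bounded, by replacing $G_x$ with $jG_x$, where $0\le j(k)\le1$. If $\sH\ge-\eta$ with $\eta\ge0$, then for all $0<\nu\le\infty$,
\[
\big\|\mathrm d\Gamma(\one_{4\eta\le|k|\le\nu})^{1/2}\,\one(\sH\le\eta)\big\|^2\le C\alpha\min(\nu,1).
\]
\end{lemma}

In particular, every normalized ground state $\psi$ satisfies
\begin{equation}\label{soft}
\|N_\nu^{1/2}\psi\|^2=O(\min(\nu,1)),\quad\text{uniformly in }\nu>0 .
\end{equation}

\begin{lemma}\label{compact}
Let $U$ be bounded with $H(U)\ge0$. Let $(\psi_n)$ be a bounded sequence that satisfies \eqref{soft} uniformly in $n$, with $\la\psi_n,H(U)\psi_n\ra\to0$. Then
\begin{equation}\label{vac}
\limsup_{n\to\infty}\big(\|(1-P_\Omega)\psi_n\|-C\sqrt\alpha\,\|\psi_n\|\big)\le0 .
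\end{equation}
Suppose, in addition, that the sequence is tight, that is, $\sup_n\|\one_{|x|\ge L}\psi_n\|\to0$ as $L\to\infty$. Then a subsequence converges in norm to a vector in $\ker H(U)$.
\end{lemma}

Next, we localize the electron. Fix $L_0\ge2$, let $r$ be large, and set
\[
Z:=\{|x|\le L_0\}\cup\{|x-re_1|\le\rho r\}.
\]

\begin{lemma}\label{weights}
Let $U$ be a bounded potential with $U\ge b$ outside $Z$. Let $\psi$ be a unit vector such that one of the following holds.
\begin{enumerate}
\item[(a)] $H(U)\psi=\lambda\psi$ with $\lambda\le0$.
\item[(b)] $\psi\in\Ran\one(|\sH|\le\eta)$, where $\sH-U\ge-\eta$, $U\ge h$ outside $Z$, $0<h\le1$, and $\eta/h=o(1)$.
\end{enumerate}
Then
\begin{align}
\|(|x|/2r)^{\gamma-1}\one_{|x|\ge4r}\psi\|^2&\le16\|\one_{2r\le|x|\le4r}\psi\|^2+o(1),\label{far}\\
\|\la x\ra^{\gamma-1}\one_{|x|\le\sqrt r}\,\psi\|&=O(1),\label{near}\\
\|\operatorname{dist}(x,Z)\la x\ra^{-1}\psi\|^2&\le3/\beta .\label{atwell}
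\end{align}
In particular, $\|x\psi\|\le5r$. If $|\Theta|,|\nabla\Theta|\le1$ and $\Theta$ is supported in $\{|x|\ge\ell\}$ with $\ell\ge4r$, then
\begin{equation}\label{tail}
\|\Theta\psi\|_1=O\big((r/\ell)^{\gamma-1}\big).
\end{equation}
\end{lemma}

\subsection{Adding a resonant well}\label{sec:well}

We call $V$ \emph{critical} if $V-\kappa b\in C_c^\infty(\R^3)$ for some $\kappa\in[1,2)$, $H(V)\ge0$, and $0$ is an eigenvalue of $H(V)$. Until the end of Section \ref{sec:step}, we fix a critical $V$, its normalized ground state $\Psi$, and $L_0\ge2$ such that $V=\kappa b$ for $|x|\ge L_0$. Let $\chi_0^2+\chi_\infty^2=1$ be a smooth partition of unity on the scale $\sqrt r$, with $\chi_0,\chi_\infty\ge0$, $\chi_0=1$ for $|x|\le\sqrt r/2$, and $\chi_0=0$ for $|x|\ge\sqrt r$. For the vectors of Lemma \ref{weights}, \eqref{near} gives
\begin{equation}\label{imserr}
\||\nabla\chi_0|\psi\|^2+\||\nabla\chi_\infty|\psi\|^2=O(r^{-\gamma}).
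\end{equation}

\begin{lemma}\label{tuning}
There is a critical potential of the form $b-\mu W_r$, with $0\le\mu\le1$. If $V$ is critical and $r$ is large, there are $0\le s=O(r^{-\gamma})$ and $0\le\mu\le1$ such that
\[
V':=V+sb-\mu W_r
\]
is critical, with a normalized ground state $\Psi'$ satisfying $\la\Psi,\Psi'\ra=2^{-1/2}$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, let $\mu(s)$ be the largest $\mu\ge0$ with $H(V+sb-\mu W_r)\ge0$. By \eqref{binds} and \textbf{(K1)}, $\mu(s)\le1$. The set of admissible pairs $(s,\mu)$ is closed and convex, so $\mu(\cdot)$ is continuous.

For $\mu>\mu(s)$, there is a ground state of negative energy, by \textbf{(K1)}. These states satisfy \eqref{soft} and are tight by \eqref{far}. Letting $\mu\downarrow\mu(s)$ and applying Lemma \ref{compact}, we obtain a normalized vector $\Psi_s\in\ker H(V+sb-\mu(s)W_r)$. The same argument, with $V=b$ and $s=0$, proves the first assertion.

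By \textbf{(K2)} and Lemma \ref{compact}, the function $s\mapsto|\la\Psi,\Psi_s\ra|^2$ is continuous. It equals $1$ at $s=0$, because $\Psi$ has non-positive energy for the non-negative operator $H(V-\mu(0)W_r)$. Suppose that it is at least $1/2$ at some $s$. Then $\|\one_{|x|\le L}\Psi_s\|\ge1/2$ for an $L$ depending only on $\Psi$. Since $H(V)\ge0$ and $\chi_0W_r=0$, \eqref{IMS} and \eqref{imserr} give
\[
s\,\la\chi_0\Psi_s,b\,\chi_0\Psi_s\ra\le\tfrac12\||\nabla\chi_0|\Psi_s\|^2=O(r^{-\gamma}).
\]
Hence $s=O(r^{-\gamma})$. In particular, the function is less than $1/2$ at $s=1$ if $r$ is large, and the intermediate value theorem concludes the proof.
\end{proof}

We now introduce an infrared cutoff. For $0<\sigma\le r^{-200}$, set
\[
R:=\sigma^{-1/100}\ge r^2,\qquad\text{so that}\qquad (r/R)^{\gamma-1}\le\sigma^{10}.
\]
Let $j_<,j_>\ge0$ be fixed smooth functions of $|k|/\sigma$ with $j_<^2+j_>^2=1$, $j_<=1$ for $|k|\le\sigma$, and $j_<=0$ for $|k|\ge2\sigma$. Define
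\begin{align*}
v_\sigma&:=p+a^*(j_>G_x)+a(j_>G_x),\qquad c_\sigma:=\int\omega j_<^2\,|e_1\cdot G_0|^2dk=O(\sigma^3),\\
U_\sigma&:=V'+R^{-2}\one_{|x|>R}+c_\sigma|x|^2\one_{|x|\le R}.
\end{align*}
Let $K_\sigma$ be the restriction of $\frac12v_\sigma^2+H_f-\Sigma+U_\sigma$ to the reducing subspace $\cH_\sigma\subset\cH$ of vectors with no photons of energy less than $\sigma$. The restriction does not change the bottom of the spectrum. Note that $U_\sigma\ge\max(b,R^{-2})$ outside $Z$.

\begin{lemma}\label{twolevel}
For large $r$ there is $\sigma\le r^{-200}$ such that $K:=K_\sigma$ has the following properties. One has $K-U_\sigma\ge-O(\sigma^{3/2})$. The spectrum of $K$ in $(-\infty,\sigma/4]$ consists of two simple eigenvalues
\[
E_0=O(\sigma^{3/2}),\qquad \sigma/100<E_1\le\sigma/40 .
\]
There are corresponding normalized eigenvectors $u_0,u_1$ that satisfy \eqref{soft} and the conclusions of Lemma \ref{weights}, and such that, with $u_\pm:=2^{-1/2}(u_0\pm u_1)$,
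\begin{equation}\label{vectors}
u_0=\Psi'+O(\sigma^{1/4}),\qquad u_+=\Psi+o(1),\qquad \chi_0u_-=o(1),\qquad |\la u_0,xu_1\ra|\ge r/9 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Changing the cutoff.} Let $0\le\sigma'\le\sigma$, with $v_0:=v$. Then $v_{\sigma'}-v_\sigma=a^*(F_x)+a(F_x)$, where $F_x$ is divergence-free in $x$, supported in $\{|k|\le2\sigma\}$, and of norm $O(\sigma)$. Commuting $a(F_x)$ through $v_\sigma$ produces a term $O(\sigma^2)$. If $\psi$ satisfies \eqref{soft}, then $\|a(F_x)\psi\|=O(\sigma^{3/2})$. If also $\|\psi\|_1=O(1)$, it follows that
\begin{equation}\label{compare}
\la\psi,(v_{\sigma'}^2-v_\sigma^2)\psi\ra=O(\sigma^{3/2}).
\end{equation}
Consider unit vectors in $\cH_\sigma$ whose spectral support lies within $\sigma^2$ of $\inf\spec K_\sigma$. They satisfy \eqref{soft}, by Lemma \ref{number} applied after a shift of the energy. Since $H(V')\ge0$ and $U_\sigma\ge V'$, \eqref{compare} yields $K_\sigma\ge-O(\sigma^{3/2})$. The same argument without potential gives $K_\sigma-U_\sigma\ge-O(\sigma^{3/2})$.

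Let $S_\sigma:=\Ran\one(K_\sigma\le\sigma/4)$. Every unit vector $\psi\in S_\sigma$ satisfies \eqref{soft}, by Lemma \ref{number}. It satisfies hypothesis (b) of Lemma \ref{weights}, with $\eta=\sigma^{1/2}$ and $h=R^{-2}$. By \eqref{compare}, $\la\psi,H(V')\psi\ra=O(\sigma)$.

\smallskip\noindent
\textbf{Step 2: $\dim S_\sigma\le2$.} Let $\psi\in S_\sigma$ be a unit vector, and put $\psi_0=\chi_0\psi$, $\psi_\infty=\chi_\infty\psi$. By \eqref{IMS}, \eqref{imserr} and $H(V')\ge0$, both vectors have $H(V')$-energy $o(r^{-2})$. Their $H(V)$-energy is therefore $o(1)$. We apply Lemma \ref{compact}, with $U=V$, along arbitrary sequences $r\to\infty$. The vectors $\psi_0$ are tight by \eqref{near}, so \textbf{(K2)} gives
\begin{equation}\label{left}
\psi_0=\la\Psi,\psi\ra\Psi+o(1).
\end{equation}
Suppose now that $\psi\perp q_r\otimes\Omega$. Then also $\psi_\infty\perp q_r\otimes\Omega$. On the support of $\chi_\infty$ we have $V'\ge b-W_r$. Hence \eqref{BS} and \eqref{vac} give
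\[
r^2\la\psi_\infty,b\,\psi_\infty\ra\le C\|(1-P_\Omega)\psi_\infty\|^2+o(1)\le C\alpha\|\psi_\infty\|^2+o(1).
\]
On the other hand, by \eqref{far},
\[
\|\psi_\infty\|^2\le17\|\one_{|x|\le4r}\psi_\infty\|^2+o(1)\le r^2\la\psi_\infty,b\,\psi_\infty\ra+o(1).
\]
For small $\alpha$, we conclude that $\psi_\infty=o(1)$. Thus
\begin{equation}\label{kernel}
\psi=\la\Psi,\psi\ra\Psi+o(1)\quad\text{for all unit vectors }\psi\in S_\sigma\text{ orthogonal to }q_r\otimes\Omega .
\end{equation}
Two such vectors cannot be orthogonal. So $\dim S_\sigma\le2$ for large $r$ and all $\sigma\le r^{-200}$.

\smallskip\noindent
\textbf{Step 3: Choice of $\sigma$.} Let $E_0(\sigma)\le E_1(\sigma)$ be the two lowest min-max values of $K_\sigma$. Unit vectors $\psi\in\operatorname{span}(\Psi,\Psi')$ satisfy \eqref{soft}, and \eqref{far} gives $\la\psi,(U_\sigma-V')\psi\ra=O(\sigma^2)$. The projection of $\psi$ onto $\cH_\sigma$ differs from $\psi$ by $O(\sigma^{1/2})$. By Step 1, its $K_\sigma$-energy is at most $\la\psi,H(V')\psi\ra+O(\sigma^{3/2})$. Taking $\psi=\Psi'$, we find $E_0(\sigma)=O(\sigma^{3/2})$. On the whole span, $\la\psi,H(V')\psi\ra=O(s)=O(r^{-\gamma})$. Hence $E_1(\sigma)\le\sigma/100$ for $\sigma=r^{-200}$.

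Fix a large $r$, and let $\sigma_n=2^{-n}r^{-200}$. If $E_1(\sigma_n)\le\sigma_n/100$, we use $S_{\sigma_n}$ as a trial space for $K_{\sigma_{n+1}}$. Since $U_{\sigma_{n+1}}\le U_{\sigma_n}+O(\sigma_n^2)$, \eqref{compare} gives $E_1(\sigma_{n+1})\le\sigma_{n+1}/40$.

The inequality $E_1(\sigma_n)\le\sigma_n/100$ cannot hold for all $n$. Otherwise we could choose an orthonormal pair in each $S_{\sigma_n}$. By Step 1, \eqref{far} and Lemma \ref{compact}, a subsequence of these pairs would converge to an orthonormal pair in $\ker H(V')$, contradicting \textbf{(K2)}. We let $\sigma$ be the first $\sigma_n$ for which the inequality fails. The assertions on the spectrum follow.

\smallskip\noindent
\textbf{Step 4: The eigenvectors.} The projection of $\Psi'$ onto $\cH_\sigma$ has $K$-energy $O(\sigma^{3/2})$, and $E_1-E_0\ge\sigma/200$. So $\Psi'=u_0+O(\sigma^{1/4})$ for a suitable phase of $u_0$. By \eqref{kernel}, $\Psi$ lies within $o(1)$ of $S_\sigma$. Since $\la\Psi,\Psi'\ra=2^{-1/2}$, we can choose the phase of $u_1$ so that $u_+=\Psi+o(1)$. Then \eqref{left} gives $\chi_0u_-=o(1)$.

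If $|x|\ge\sqrt r/2$ and $|x-re_1|\ge r/2$, then $\operatorname{dist}(x,Z)\ge\la x\ra/5$. By \eqref{atwell}, the probability that $|x-re_1|\ge r/2$ in the state $u_-$ is at most $75/\beta+o(1)$. Together with $\|xu_-\|\le5r$, this shows that $\la u_-,x_1u_-\ra\ge r/4$. Moreover,
\[
|\la u_+,x_1u_\pm\ra|\le5r\|u_+-\Psi\|+\|x\Psi\|=o(r).
\]
Hence $\la u_0,x_1u_1\ra=-\frac12\la u_-,x_1u_-\ra+o(r)$, which proves the last bound in \eqref{vectors}.
\end{proof}

From now on, $\sigma=\sigma(r)$ is as in Lemma \ref{twolevel}, and $S:=\operatorname{span}(u_0,u_1)$.

\subsection{Factorization of Fock space and radiative decay}\label{sec:fact}

Let $\cF_<$ be the Fock space over $\{|k|\le2\sigma\}$, with field energy $H_f^<$, and let $\cH^\sharp:=\cH_\sigma\otimes\cF_<$. On $\cH^\sharp$, the norms $\|\cdot\|_l$ include $H_f^<$, and creation and annihilation operators act on the second factor unless stated otherwise. Following \cite{DG}, let $\check\Gamma:\cH\to\cH^\sharp$ be the isometry that acts trivially on the electron, maps $\Omega$ to $\Omega\otimes\Omega$, and satisfies
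\[
\check\Gamma a^*(g)=\big(a^*(j_>g)\otimes\one+\one\otimes a^*(j_<g)\big)\check\Gamma .
\]
The same relation holds for $a(g)$, and $\check\Gamma H_f=(H_f+H_f^<)\check\Gamma$. We compose $\check\Gamma$ with a Pauli--Fierz transformation of the soft photons:
\[
\iota:=e^{ix\cdot A_<(0)}\,\check\Gamma,\qquad A_<(x):=a^*(j_<G_x)+a(j_<G_x).
\]
Conjugation by $e^{ix\cdot A_<(0)}$ sends $p$ to $p-A_<(0)$ and $a(k)$ to $a(k)-ij_<x\cdot G_0(k)$, and leaves $A_<(x)$ unchanged. Let $\zeta(x)$ be a smooth cutoff on the scale $R$, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$. Set
\begin{align*}
w(k)&:=j_<(k)\,\zeta\big((G_x-G_0)(k)\cdot v_\sigma-i\omega\,x\cdot G_0(k)\big)\zeta,\qquad B:=A_<(x)-A_<(0),\\
H^\sharp&:=K+H_f^<+H_I,\qquad H_I:=\int\big(w(k)a^*(k)+w(k)^*a(k)\big)\,dk .
\end{align*}
Expanding the transformed kinetic energy and field energy, we find that
\begin{equation}\label{intertwine}
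\iota H(V')=(H^\sharp+\tfrac12B^2)\iota,\qquad H(V')\iota^*=\iota^*(H^\sharp+\tfrac12B^2)
\end{equation}
on vectors supported in $\{|x|\le R\}$. The term $c_\sigma|x|^2$ produced by the field energy is contained in $U_\sigma$.

Write $k=\omega n$. Since $\sigma R\le1$, the definition of $w$ gives, for $l=0,1$ and $m\ge0$,
\begin{equation}\label{wsymbol}
\|\partial_\omega^mw(\omega n)\varphi\|_l+\|\partial_\omega^mw(\omega n)^*\varphi\|_l=O(R\omega^{1/2-m})\|\varphi\|_{l+1}.
\end{equation}
Also $w=0$ for $\omega\ge2\sigma$. The standard bounds on creation and annihilation operators then yield
\begin{equation}\label{HI}
\|H_I(\varphi\otimes\Omega)\|_l=O(R\sigma^2)\|\varphi\|_{l+1},\qquad \|H_I\Xi\|=O(R\sigma^{3/2})\|\Xi\|_2,
\end{equation}
and, for $\Xi$ supported in $\{|x|\le R\}$,
\begin{equation}\label{B2}
\|B^2\Xi\|=O(R^2\sigma^3)\|(H_f^<+\sigma)\Xi\|.
\end{equation}
By \eqref{HI}, both $H^\sharp$ and $H^\sharp-U_\sigma$ are at least $-O(R\sigma^{3/2})$. Lemma \ref{weights} therefore applies to the range of
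\[
\Pi^\sharp:=\one(H^\sharp\le\sigma^{1/2}).
\]
Since $K-E_0$ and $H_f^<$ are non-negative and commute, \eqref{HI} also gives
\begin{equation}\label{Hf}
\|H_f^<\Xi\|\le2\|H^\sharp\Xi\|+O(R\sigma^{3/2})\|\Xi\|.
\end{equation}

If $\varphi$ has no photons of energy less than $2\sigma$, then $\iota\varphi=\varphi\otimes\Omega+O(\sigma)\|x\varphi\|$. By \eqref{soft} and \eqref{vectors}, it follows that
\begin{equation}\label{iotau}
\iota\Psi'=u_0\otimes\Omega+O(\sigma^{1/4}),\qquad \iota u_1=u_1\otimes\Omega+O(\sigma^{1/2}).
\end{equation}
Let $g$ be a unit vector in $\mathfrak h$ supported in $\{|k|\le\sigma\}$. Then $\iota$ intertwines $a^*(g)$ and $a(g)$ with the same operators on $\cF_<$, up to multiplication by a function $O(\sigma|x|)$. Using $\|a(g)\Psi'\|=O(\sigma^{1/2})$ and $\|a^*(g)\Xi\|^2=\|\Xi\|^2+\|a(g)\Xi\|^2$, we obtain
\begin{equation}\label{iotaf}
\iota\,a^*(g)\Psi'=u_0\otimes a^*(g)\Omega+o(1).
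\end{equation}

The next lemma, proven in Appendix \ref{appB}, says that the upper level decays by emitting one photon.

\begin{lemma}\label{decay}
Let $\Xi_t:=e^{-itH^\sharp}(u_1\otimes\Omega)$ and $T:=\sigma^{-31/10}$. There is a unit vector $f\in\mathfrak h$, supported in $\{\sigma/400\le|k|\le\sigma\}$, such that
\begin{enumerate}
\item[(a)] $\Xi_T=u_0\otimes a^*(f_T)\Omega+o(1)$;
\item[(b)] $\la G_x,f_t\ra=O((\sigma^3t)^{-m})$ for $|x|\le t/2$ and every $m\ge0$;
\item[(c)] for all $t\ge0$, $\Xi_t$ lies within $o(1)$ of $(S\otimes\cF_<)\cap(u_0\otimes\Omega)^\perp$.
\end{enumerate}
\end{lemma}

We use it to construct an approximate solution of the Schr\"odinger equation for $H(V')$. Let $\theta(x)=\zeta(2x)$, and set
\begin{equation}\label{curve}
\varphi(t):=2^{-1/2}\big(\Psi'+\varphi_1(t)\big),\qquad
\varphi_1(t):=\begin{cases}\iota^*\theta\,\Pi^\sharp\Xi_t,&0\le t\le T,\\ a^*(f_t)\Psi',&t>T.\end{cases}
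\end{equation}

\begin{lemma}\label{approx}
The curve \eqref{curve} has the following properties.
\begin{enumerate}
\item[(a)] $\varphi(0)=\Psi+o(1)$. For $t\le T$, the vector $\varphi_1(t)$ is supported in $\{|x|\le R\}$, $\|\varphi_1(t)\|_1=O(1)$, and $\|\varphi_1(t)-\varphi_1(0)\|_1=O(\sigma t)$.
\item[(b)] The jump of $\varphi$ at $T$ is $o(1)$, and $\big(\int_0^T+\int_T^\infty\big)\|(H(V')-i\partial_t)\varphi(t)\|\,dt=o(1)$.
\item[(c)] For every $t\ge0$, $\varphi(t)=\iota^*\Upsilon_t+o(1)$, with $\Upsilon_t\in S\otimes\cF_<$ and $\|\Upsilon_t\|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{HI}, $\|H^\sharp\Xi_t\|_1=O(\sigma)$. Together with \eqref{tail}, this gives $\theta\Pi^\sharp\Xi_t=\Xi_t+o(1)$. The map $\iota^*\theta$ is uniformly bounded for $\|\cdot\|_1$. So (a) follows from \eqref{iotau} and \eqref{vectors}. Part (c) and the bound on the jump follow from Lemma \ref{decay}(a),(c), \eqref{iotau} and \eqref{iotaf}.

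For $t<T$, \eqref{intertwine} gives
\[
(H(V')-i\partial_t)\varphi_1(t)=\iota^*\big([H^\sharp,\theta]+\tfrac12B^2\theta\big)\Pi^\sharp\Xi_t .
\]
The first term is $O(\sigma^{10})$, by \eqref{tail}. The second is $O(R^2\sigma^{7/2})$, by \eqref{B2} and \eqref{Hf}. The integral over $[0,T]$ is thus $O(R^2\sigma^{2/5})=o(1)$. For $t>T$,
\[
(H(V')-i\partial_t)\varphi_1(t)=\la G_x,f_t\ra\cdot v\Psi' .
\]
We use Lemma \ref{decay}(b) for $|x|\le t/2$ and \eqref{tail} for $|x|\ge t/2$. The norm is $O((\sigma^3t)^{-40})+O((r/t)^{\gamma-1})$, whose integral over $[T,\infty)$ is $o(1)$.
\end{proof}

\subsection{Decoupling of the photons emitted earlier}\label{sec:step}

Let $\cF_1$ be the Fock space over $\{|k|<1\}$. Let $\mathfrak h_0$ consist of the smooth functions with compact support in the open unit ball minus the $k_3$-axis. For $g\in\mathfrak h_0$, the Weyl operator $D(g):=e^{a^*(g)-a(g)}$ satisfies
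\begin{equation}\label{cook}
(H(U)-i\partial_t)D(g_t)=D(g_t)\big(H(U)-i\partial_t+m_t\cdot v+\tfrac12m_t^2\big),\qquad m_t(x):=2\Re\la G_x,g_t\ra .
\end{equation}
The function $m_t$ solves the wave equation with Schwartz initial data. Hence
\begin{equation}\label{wave}
|m_t(x)|\le C_g\la t\ra^{-1}\la t-|x|\ra^{-2}.
\end{equation}
By the Cauchy--Schwarz inequality in $t$, for every fixed vector $\varphi$,
\begin{equation}\label{cookint}
\int_{T_0}^\infty\|m_t\varphi\|\,dt\le C_g\,T_0^{-1/2}\|\varphi\| .
\end{equation}

Let $X$ be a finite linear combination of operators $D(g)$, $g\in\mathfrak h_0$, and $X_t:=e^{-itH_f}Xe^{itH_f}$. By \eqref{cook} and \eqref{cookint}, the limit
\begin{equation}\label{waveop}
\cW_VX\Omega:=\lim_{t\to\infty}e^{itH(V)}X_t\Psi
\end{equation}
exists. For every $g\in\mathfrak h$, $D(g_t)$ converges weakly to $e^{-\|g\|^2/2}$, by the Riemann--Lebesgue lemma. It follows that $\cW_V$ is well defined and extends to an isometry $\cF_1\to\cH$. It also follows that $\psi_t=e^{-itH(V)}\cW_V\Phi$ satisfies
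\begin{equation}\label{limit}
\lim_{t\to\infty}\la\psi_t,\mathsf O(x)D(g_t)\psi_t\ra=\la\Psi,\mathsf O(x)\Psi\ra\,\la\Phi,D(g)\Phi\ra
\end{equation}
for all $\Phi\in\cF_1$, $g\in\mathfrak h$ and bounded functions $\mathsf O$.

Formula \eqref{waveop} remains true with $Xa^*(g)$ in place of $X$, for any $g\in\mathfrak h$ supported in the unit ball. Indeed, $\Psi$ lies in the domain of $N^{1/2}$. Hence $a(g_t)\Psi\to0$, and $\epsilon^{-1}(D(\epsilon g_t)-1)\Psi$ converges to $(a^*(g_t)-a(g_t))\Psi$ as $\epsilon\to0$, uniformly in $t$. This proves the claim for $g\in\mathfrak h_0$, and the general case follows by density.

\begin{lemma}\label{step}
Fix $L<\infty$ and a unit vector $\Phi\in\cF_1$ such that $N_\nu\Phi=0$ for some $\nu>0$. Set $\Phi':=2^{-1/2}(1+a^*(f))\Phi$ and
\[
\psi_t:=e^{-itH(V)}\cW_V\Phi,\qquad \psi_t':=e^{-itH(V')}\cW_{V'}\Phi' .
\]
Let $\mathsf O_t$ be either $\one_{|x|\le L}$ or $\one_{|x|\ge t^{1/50}}$. Then, as $r\to\infty$,
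\[
\psi_0'=\psi_0+o(1),\qquad \|\mathsf O_t\psi_t'\|\le\|\mathsf O_t\psi_t\|+o(1)\quad\text{uniformly in }t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\delta>0$, and choose $X$ as above with $\|X\Omega-\Phi\|\le\delta$. We first show that, for each $g$ occurring in $X$,
\begin{equation}\label{cookmain}
\int_{T_0}^\infty\|m_t\cdot v\,\varphi(t)\|\,dt=O(T_0^{-1/2})+o(1).
\end{equation}
The contribution of $\Psi'$ is controlled by \eqref{cookint}. For $\varphi_1$, we distinguish three ranges of times.
\begin{itemize}
\item For $t\le\sigma^{-1/2}$, we replace $\varphi_1(t)$ with $\varphi_1(0)$ and use \eqref{cookint}. By Lemma \ref{approx}(a) and \eqref{wave}, the error is $O(\sigma^{1/2})$.
\item For $\sigma^{-1/2}\le t\le T$, the vector $\varphi_1(t)$ is supported in $\{|x|\le t/2\}$. The integrand is $O(t^{-3})$.
\item For $t>T$, we commute $a^*(f_t)$ to the left and use $\|a^*(f_t)(H_f+1)^{-1/2}\|=O(\sigma^{-1/2})$. Since $\|\Psi'\|_2=O(1)$, \eqref{cookint} bounds the integral by $O((\sigma T)^{-1/2})$.
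\end{itemize}
This proves \eqref{cookmain}. The term $m_t^2$ in \eqref{cook} is $O(t^{-2})$.

We write $\approx$ for equality up to $C\delta+o(1)$, and fix $T_0$ large, independently of $r$. Then $\psi_t\approx X_t\Psi$ for $t\ge T_0$. Since $\|V'-V\|_\infty=o(1)$, Lemma \ref{approx}(a) gives $e^{-iT_0H(V')}\psi_0\approx X_{T_0}\varphi(T_0)$. Cook's method, with \eqref{cook}, \eqref{cookmain} and Lemma \ref{approx}(b), now yields
\begin{equation}\label{follow}
e^{-itH(V')}\psi_0\approx X_t\varphi(t)\qquad\text{for all }t\ge T_0 .
\end{equation}
Letting $t\to\infty$, we find $\psi_0\approx2^{-1/2}\cW_{V'}X(1+a^*(f))\Omega$. For large $r$, the operators $a(f)$ and $a^*(f)$ commute with $X$, and $a(f)\Phi=0$. So $2^{-1/2}X(1+a^*(f))\Omega$ lies within $\delta$ of $\Phi'$, and $\psi_0'\approx\psi_0$.

For $t\le\sigma^{-1/2}$, we have $\psi_t'\approx\psi_t$. This follows from $\|V'-V\|_\infty=o(1)$ if $t\le T_0$, and from \eqref{follow} and $\varphi(t)=\Psi+o(1)$ otherwise.

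Let $t\ge\sigma^{-1/2}$. For large $r$, the functions $g$ in $X$ are supported in $\{|k|>2\sigma\}$. Hence $\mathsf O_tX_t\iota^*=\iota^*(\mathsf O_tX_t\otimes\one)$. By Lemma \ref{approx}(c),
\[
\|\mathsf O_tX_t\varphi(t)\|\le\|\mathsf O_tX_tu_+\|+\|X\|\,\|\mathsf O_tu_-\|+o(1).
\]
Here $u_+=\Psi+o(1)$ and $\mathsf O_tu_-=o(1)$. For the first choice of $\mathsf O_t$, the latter follows from \eqref{vectors}. For the second, it follows from \eqref{far}, because $t^{1/50}\ge R$. Thus $\|\mathsf O_t\psi_t'\|\le\|\mathsf O_t\psi_t\|+C\delta+o(1)$. Since $\delta$ is arbitrary, the lemma is proven.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V_1=b-\mu_0W_{r_0}$ be critical. Suppose that we have constructed critical potentials $V_1,\dots,V_j$, with ground states $\Psi_1,\dots,\Psi_j$, and unit vectors $f_1,\dots,f_{j-1}$ with disjoint supports at a positive distance from $0$. For $i\le j$, set
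\[
\Phi_{i,j}:=\prod_{l=i}^{j-1}\frac{1+a^*(f_l)}{\sqrt2}\,\Omega,\qquad \psi^{i,j}_t:=e^{-itH(V_j)}\cW_{V_j}\Phi_{i,j}.
\]

Let $n=j-i\ge1$ and $F=n^{-1/2}\sum_{l=i}^{j-1}f_l$. In the state $\Phi_{i,j}$, the field $\phi(F)=a^*(F)+a(F)$ has mean $\sqrt n$ and variance $1$. By \eqref{limit}, the distribution of $\phi(F_t)$ in the state $\psi_t^{i,j}$ converges weakly to that of $\phi(F)$ in $\Phi_{i,j}$. So $\|\one(\phi(F_t)\le\sqrt n/2)\psi_t^{i,j}\|\le3/\sqrt n$ for large $t$. On the other hand, $\|\phi(F_t)\one(N\le M)\|\le2\sqrt{M+1}$. Hence there is $t_j>t_{j-1}+j$, with $t_0=0$, such that
\begin{equation}\label{many}
\|\one(N\le M)\psi_t^{i,j}\|\le7\sqrt{(M+1)/(j-i)}\qquad\text{for all }i<j,\ M\ge0,\ t\ge t_j-j .
\end{equation}

We now apply Sections \ref{sec:well}--\ref{sec:step} to $V_j$, and set $V_{j+1}:=V_j'$ and $f_j:=f$. We choose $r=r_j\ge4r_{j-1}$ so large that the following hold.
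\begin{itemize}
\item The support of $f_j$ is disjoint from those of $f_1,\dots,f_{j-1}$.
\item $\|V_{j+1}-V_j\|_\infty\le2^{-j}/(t_j+j)$.
\item The errors in Lemma \ref{step} are at most $2^{-j}$ for $\Phi=\Phi_{i,j}$, $i\le j$, and $L=1,\dots,j$.
\item $\|\one_{|x|\le L}\Psi_{j+1}\|\le2^{-1/2}\|\one_{|x|\le L}\Psi_j\|+2^{-j}$ for $L=1,\dots,j$. This is possible by \eqref{vectors}.
\end{itemize}
The potentials converge uniformly to $V=\kappa b-\sum_{j\ge0}\mu_jW_{r_j}$, with $1\le\kappa\le2$ and $0\le\mu_j\le1$. The wells have disjoint supports, so \eqref{symbol} holds. Also $H:=H(V)\ge0$.

For each $i$, the vectors $\psi_0^{i,j}$ converge to a unit vector $\psi^i$, and $\psi_t^{i,j}\to e^{-itH}\psi^i$ for each fixed $t$. Summing the errors, we obtain, for $j\ge\max(i,L)$ and all $t\ge0$,
\[
\|\mathsf O_te^{-itH}\psi^i\|\le\|\mathsf O_t\psi_t^{i,j}\|+2^{1-j}.
\]
By \eqref{limit}, as $t\to\infty$ the first term on the right tends to $\|\one_{|x|\le L}\Psi_j\|$ if $\mathsf O_t=\one_{|x|\le L}$, and to $0$ if $\mathsf O_t=\one_{|x|\ge t^{1/50}}$. By construction, $\|\one_{|x|\le L}\Psi_j\|\to0$ as $j\to\infty$. So $\psi^i$ satisfies (i), and it satisfies (ii) with the exponent $1/50$.

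For $|t-t_j|\le j$, we have $\|e^{-itH}\psi^i-\psi_t^{i,j}\|\le2^{2-j}$. With \eqref{many}, it follows that every vector $e^{-isH}\psi^i$, $s\in\R$, satisfies (i)--(iii), with the same times $t_j$. So does every vector in their closed linear span, which contains $\one(H\le E_*)\psi^i$.

Finally, $\|\psi^i-\Psi_i\|\le2^{1-i}$ and $\|H\Psi_i\|\le\|V-V_i\|_\infty\to0$. Hence $\one(H\le E_*)\psi^i\ne0$ for large $i$, and we take for $\psi$ its normalization.
\end{proof}

\appendix

\section{Proofs of the localization lemmas}\label{appA}

\subsection{Proof of Lemma \ref{number}}

Here $v$ denotes the velocity operator of $\sH$. It suffices to treat $\eta>0$. For $\xi\in\R^3$,
\[
e^{-i\xi\cdot x}\sH e^{i\xi\cdot x}=\sH+\xi\cdot v+\tfrac12\xi^2\ge-\eta,\qquad\text{so that}\qquad \pm\xi\cdot v\le\sH+\eta+\tfrac12\xi^2 .
\]
Let $4\eta\le\omega\le1$ and $M:=\sH+\omega\ge3\omega/4$. The choice $\xi=\omega^{1/2}\varepsilon(k)$ gives
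\[
\|M^{-1/2}\,\varepsilon(k)\cdot v\,M^{-1/2}\|\le\omega^{-1/2}.
\]
The choice $\xi=2k$ gives $e^{ik\cdot x}Me^{-ik\cdot x}\ge\frac12\sH+\frac38\omega\ge\frac14M$, and hence
\[
\|M^{-1/2}e^{-ik\cdot x}M^{1/2}\|\le2 .
\]
With $\Pi=\one(\sH\le\eta)$, these two bounds yield $\|M^{-1}G_x(k)\cdot v\,\Pi\|\le3\sqrt\alpha/\omega$.

The pull-through formula reads
\[
a(k)\Pi=M^{-1}a(k)\sH\Pi-j(k)M^{-1}G_x(k)\cdot v\,\Pi .
\]
Let $\mathcal N$ be the norm of the map $\psi\mapsto a(\cdot)\Pi\psi$ from $\cH$ to $L^2(\{4\eta\le|k|\le\nu\};\cH)$. It is finite, because $H_f^{1/2}\Pi$ is bounded. Since $\|M^{-1}\|\le1/(3\eta)$ and $\|\sH\Pi\|\le\eta$, we obtain
\[
\mathcal N\le\tfrac13\mathcal N+3\sqrt\alpha\,\Big(\int_{|k|\le\min(\nu,1)}\omega^{-2}dk\Big)^{1/2}.
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{compact}}

For every $\nu>0$, Lemma \ref{number} with $\eta=\nu/4$ gives
\[
\|(1-P_\Omega)\psi_n\|\le\|N_\nu^{1/2}\psi_n\|+C\sqrt\alpha\,\|\psi_n\|+\|\one(H(U)>\nu/4)\psi_n\| .
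\]
Letting $n\to\infty$ and then $\nu\to0$ proves \eqref{vac}.

Suppose that the sequence is tight, and pass to a weak limit $\psi$. Then $\psi\in\ker H(U)$, so $\psi$ satisfies \eqref{soft}. The sequence $\psi_n-\psi$ satisfies the hypotheses of the lemma. It is tight, weakly null, and bounded in $\|\cdot\|_1$. By Rellich's theorem, $P_\Omega(\psi_n-\psi)\to0$. If $C\sqrt\alpha<1$, then \eqref{vac} shows that $\psi_n-\psi\to0$. \qed

\subsection{Proof of Lemma \ref{weights}}

Let $\Theta\ge0$ be a bounded Lipschitz function vanishing on $Z$, and $d_\Theta:=(|\nabla\Theta|^2-b\Theta^2)_+$. We claim that
\begin{equation}\label{agmon}
\|b^{1/2}\Theta\psi\|^2\le2\la\psi,d_\Theta\psi\ra+o(1)\|d_\Theta\|_\infty .
\end{equation}
In case (a), this follows at once from \eqref{IMS} and $H(0)\ge0$. In case (b), let $\Pi=\one(|\sH|\le\eta)$. Then \eqref{IMS} gives
\[
\la\Theta\psi,(U-\eta)\Theta\psi\ra\le\eta\|\Theta\Pi\|^2+\tfrac12\||\nabla\Theta|\psi\|^2 .
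\]
Outside $Z$ we have $U-\eta\ge\frac34U$ and $U\ge b$. Therefore
\[
\tfrac14\la\Theta\psi,U\Theta\psi\ra\le\eta\|\Theta\Pi\|^2+\tfrac12\la\psi,d_\Theta\psi\ra .
\]
Taking the supremum over $\psi$ gives $\|\Theta\Pi\|^2\le4\|d_\Theta\|_\infty/h$. Inserting this bound proves \eqref{agmon}. The estimate extends to unbounded $\Theta$, because replacing $\Theta$ with $\min(\Theta,n)$ does not increase $d_\Theta$.

We apply \eqref{agmon} to three weights.
\begin{itemize}
\item Let $\Theta=((|x|/2r)^\gamma-1)_+$. Since $\beta=8\gamma^2$, $d_\Theta$ vanishes where $\Theta\ge1$. Hence $d_\Theta\le\gamma^2r^{-2}\one_{2r\le|x|\le4r}$. For $|x|\ge4r$, we have $\Theta/\la x\ra\ge(|x|/2r)^{\gamma-1}/(8r)$. This gives \eqref{far}.
\item Let $\Theta=\big(\min\{|x|/L_0,\ r/(2|x|)\}^\gamma-1\big)_+$. Then $d_\Theta\le4\gamma^2$, and the minimum equals $|x|/L_0$ for $|x|\le\sqrt r$. This gives \eqref{near}.
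\item Let $\Theta=\operatorname{dist}(x,Z)$. Then $d_\Theta\le1$, which gives \eqref{atwell}.
\end{itemize}
Finally, \eqref{tail} follows from \eqref{IMS}, the equivalence of the form norm with $\|\cdot\|_1$, and \eqref{far}. In case (b), we apply \eqref{far} also to $\sH\psi/\|\sH\psi\|$. \qed

\section{Proof of Lemma \ref{decay}}\label{appB}

\subsection{The survival amplitude}

Let $u(t)\in\cH_\sigma$ be the component of $\Xi_t$ along the vacuum of $\cF_<$, and $c(t):=\la u_1,u(t)\ra$. By \eqref{HI},
\begin{equation}\label{conc}
\|\Xi_t\|_2=O(1),\qquad\|(H^\sharp-E_1)\Xi_t\|_1=O(R\sigma^2).
\end{equation}
The vacuum component of $H_I\Xi_t$ is $O(R\sigma^2)$, by \eqref{wsymbol}. Hence $\|(K-E_1)u(t)\|=O(R\sigma^2)$. The eigenvalue $E_1$ is at a distance at least $\sigma/200$ from the rest of the spectrum of $K$. Therefore
\begin{equation}\label{slow}
\|u(t)-c(t)u_1\|_2=O(R\sigma),\qquad c(t-\tau)=e^{iE_1\tau}c(t)+O(R\sigma^2\tau).
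\end{equation}
Likewise, $\|(K+H_f^<-E_1)\Xi_t\|=O(R\sigma^{3/2})$, whereas $K+H_f^<-E_1\ge\sigma/5$ on $S^\perp\otimes\cF_<$. With \eqref{slow}, this proves part (c).

Since $a(k)\Xi_0=0$, the pull-through formula gives
\[
a(k)\Xi_t=-i\int_0^te^{-i\tau(H^\sharp+\omega)}w(k)\Xi_{t-\tau}\,d\tau .
\]
We obtain the exact equation
\begin{equation}\label{memory}
i\dot c(t)-E_1c(t)=-i\int_0^td\tau\int dk\,e^{-i\omega\tau}\big\la e^{i\tau H^\sharp}(w(k)u_1\otimes\Omega),\,w(k)\Xi_{t-\tau}\big\ra .
\end{equation}
Let $M:(\cH_\sigma,\|\cdot\|_1)\to\cH^\sharp$ be bounded and independent of $k$. Then
\begin{equation}\label{kernelbound}
\int dk\,e^{-i\omega\tau}\la Mw(k)u_1,w(k)\Xi\ra=O\big(R^2\sigma^4\la\sigma\tau\ra^{-3}\big)\|M\|\,\|\Xi\|_1 .
\end{equation}
Indeed, by \eqref{wsymbol}, the $m$-th derivative of the amplitude in polar coordinates is $O(R^2\omega^{3-m})$. We can thus integrate by parts three times in $\omega$, without boundary terms.

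By \eqref{HI} and Duhamel's formula,
\[
e^{i\tau H^\sharp}(\varphi\otimes\Omega)=e^{i\tau K}\varphi\otimes\Omega+O(R\sigma^2\tau)\|\varphi\|_1 .
\]
We make this replacement in \eqref{memory}, after which only $u(t-\tau)$ contributes. We then replace $u(t-\tau)$ with $e^{iE_1\tau}c(t)u_1$, using \eqref{slow}. By \eqref{kernelbound}, the total error is $O(R^3\sigma^4)$. Extending the $\tau$-integral to infinity, we find
\begin{equation}\label{ode}
i\dot c(t)=z\,c(t)+O\big(R^3\sigma^4+R^2\sigma^3\la\sigma t\ra^{-2}\big),\qquad z:=E_1-i\Lambda,
\end{equation}
where
\[
\Lambda:=\int_0^\infty d\tau\int dk\,\big\la w(k)u_1,e^{-i\tau(K+\omega-E_1)}w(k)u_1\big\ra=O(R^2\sigma^3).
\]

\subsection{The decay rate}

Set $\omega_0:=E_1-E_0$, $w_{01}(k):=\la u_0,w(k)u_1\ra$ and
\[
J(\omega):=\omega^2\int_{S^2}|w_{01}(\omega n)|^2dn,
\]
where the polarizations are summed. The $\tau$-integrand in $\Lambda$ is integrable, and it is the Fourier transform of a spectral measure of $K+\omega-E_1$. This measure therefore has a continuous density. Only the eigenvalue $E_0$ contributes on the negative half-axis, where the density is $J(\,\cdot+\omega_0)$. Hence
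\[
\Gamma:=\Re\Lambda=\pi J(\omega_0).
\]
For $\omega\le\sigma$, expanding $e^{-ik\cdot x}$ gives
\[
w_{01}(\omega n)=-i\sqrt{\alpha\omega}\,\big(\varepsilon(n)\cdot(d+Qn)+O(\sigma R^2)\big),
\]
where $d=\la u_0,\zeta^2xu_1\ra$, and $Q$ is a matrix independent of $k$. By \eqref{vectors} and \eqref{far}, $|d|\ge r/10$. After the sum over polarizations, the cross term between $d$ and $Qn$ is odd in $n$. So
\[
\int_{S^2}|\varepsilon(n)\cdot(d+Qn)|^2dn\ge\tfrac{8\pi}3|d|^2 .
\]
Since $\alpha>0$ and $\omega_0\ge\sigma/200$, it follows that, for large $r$,
\begin{equation}\label{rate}
\sigma^3\le\Gamma=O(R^2\sigma^3).
\end{equation}
We have $\operatorname{Im}z=-\Gamma$. Solving \eqref{ode}, we obtain
\begin{equation}\label{explaw}
c(t)=e^{-izt}+O(R^3\sigma)\qquad\text{for all }t\ge0 .
\end{equation}

\subsection{The emitted photon}

Let $\chi\in C_c^\infty((1/400,1);[0,1])$ be equal to $1$ on $[1/200,1/2]$, and set
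\[
f(k):=\chi(\omega/\sigma)\,\frac{w_{01}(k)}{\omega-z}.
\]
For $m=1,2$, \eqref{wsymbol} gives $|\chi(\omega/\sigma)^mJ(\omega)-J(\omega_0)|=O(R^2\sigma^2)\min(|\omega-\omega_0|,\sigma)$. Moreover, $\Re z=\omega_0+O(\sigma^{3/2})$. By \eqref{rate},
\begin{equation}\label{lorentz}
\int\frac{\chi(\omega/\sigma)^mJ(\omega)}{|\omega-z|^2}\,d\omega=\frac{\pi J(\omega_0)}\Gamma+O(R^2\sigma^{1/2})=1+o(1).
\end{equation}
Thus $\|f\|=1+o(1)$, and it suffices to prove (a) and (b) before normalizing $f$.

In $\la G_x,f_t\ra$, the phase is $e^{-i\omega(t-n\cdot x)}$ and the amplitude has $L^1$-norm $o(1)$. For $|x|\le t/2$, each integration by parts in $\omega$ gains a factor $O((\Gamma t)^{-1})$. This proves (b). In the same way, $w(f_t):=\int\overline{f_t(k)}\,w(k)\,dk$ satisfies
\begin{equation}\label{wf}
\|w(f_t)\Xi\|=O\big(R^2\sigma^3|\log\sigma|\,\la\Gamma t\ra^{-2}\big)\|\Xi\|_1 .
\end{equation}
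The integral of the prefactor over $t\ge0$ is $O(R^2|\log\sigma|)$, and its integral over $t\ge T$ is $o(1)$.

To prove (a), let $Y:=\iota\theta\Psi'$, with $\theta(x)=\zeta(2x)$. By \eqref{iotau}, $Y=u_0\otimes\Omega+O(\sigma^{1/4})$. By \eqref{intertwine},
\[
H^\sharp Y=\iota[H(V'),\theta]\Psi'-\tfrac12B^2Y .
\]
Combining \eqref{tail}, \eqref{B2} and \eqref{Hf}, we find
\begin{equation}\label{quasi}
\|H_f^<Y\|=O(R\sigma^{3/2}),\qquad\|H^\sharp Y\|=O(R^2\sigma^4).
\end{equation}
The pull-through formula gives
\[
\frac d{dt}\la Y,a(f_t)\Xi_t\ra=-i\la H^\sharp Y,a(f_t)\Xi_t\ra-i\la Y,w(f_t)\Xi_t\ra .
\]
Since $\|a(f_t)\Xi_t\|=O(\sigma^{-1/2})$, the integral of the first term over $[0,T]$ is $O(R^2\sigma^{2/5})$. In the second term, we replace $Y$ with $u_0\otimes\Omega$, and then $u(t)$ with $e^{-izt}u_1$. By \eqref{slow}, \eqref{explaw} and \eqref{wf}, the integrated error is $O(\sigma^{1/4}R^2|\log\sigma|)=o(1)$. Using $a(f)\Xi_0=0$ and \eqref{lorentz}, we conclude that
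\begin{align*}
\la a^*(f_T)Y,\Xi_T\ra&=-i\int_0^\infty dt\int dk\,\overline{f(k)}\,w_{01}(k)\,e^{i(\omega-z)t}+o(1)\\
&=\int\frac{\chi(\omega/\sigma)J(\omega)}{|\omega-z|^2}\,d\omega+o(1)=1+o(1).
\end{align*}
By \eqref{quasi}, $\|a(f_T)Y\|^2=O(R\sigma^{1/2})$. Hence $a^*(f_T)Y=u_0\otimes a^*(f_T)\Omega+o(1)$, and this vector has norm $1+o(1)$. Since $\|\Xi_T\|=1$, part (a) follows. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975), 151--218.

\bibitem{Ar} A. Arai, Rigorous theory of spectra and radiation for a model in quantum electrodynamics, J. Math. Phys. 24 (1983), 1896--1910.

\bibitem{BCFFS} V. Bach, T. Chen, J. Faupin, J. Fr\"ohlich and I. M. Sigal, Effective dynamics of an electron coupled to an external potential in non-relativistic QED, Ann. Henri Poincar\'e 14 (2013), 1573--1597; arXiv:1202.3189.

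\bibitem{BFS} V. Bach, J. Fr\"ohlich and I. M. Sigal, Spectral analysis for systems of atoms and molecules coupled to the quantized radiation field, Comm. Math. Phys. 207 (1999), 249--290.

\bibitem{Bl} Ph. Blanchard, Discussion math\'ematique du mod\`ele de Pauli et Fierz relatif \`a la catastrophe infrarouge, Comm. Math. Phys. 15 (1969), 156--172.

\bibitem{BN} F. Bloch and A. Nordsieck, Note on the radiation field of the electron, Phys. Rev. 52 (1937), 54--59.

\bibitem{CFP} T. Chen, J. Fr\"ohlich and A. Pizzo, Infraparticle scattering states in non-relativistic QED: I. The Bloch--Nordsieck paradigm, Comm. Math. Phys. 294 (2010), 761--825.

\bibitem{DGK} W. De Roeck, M. Griesemer and A. Kupiainen, Asymptotic completeness for the massless spin-boson model, Adv. Math. 268 (2015), 62--84.

\bibitem{DG} J. Derezi\'nski and C. G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians, Rev. Math. Phys. 11 (1999), 383--450.

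\bibitem{En} V. Enss, Asymptotic completeness for quantum mechanical potential scattering. I. Short range potentials, Comm. Math. Phys. 61 (1978), 285--291.

\bibitem{FFS} J. Faupin, J. Fr\"ohlich and B. Schubnel, On the probabilistic nature of quantum mechanics and the notion of closed systems, Ann. Henri Poincar\'e 17 (2016), 689--731.

\bibitem{FS} J. Faupin and I. M. Sigal, On Rayleigh scattering in non-relativistic quantum electrodynamics, Comm. Math. Phys. 328 (2014), 1199--1254.

\bibitem{FGS1} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic electromagnetic fields in models of quantum-mechanical matter interacting with the quantized radiation field, Adv. Math. 164 (2001), 349--398.

\bibitem{FGS2} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Rayleigh scattering, Ann. Henri Poincar\'e 3 (2002), 107--170.

\bibitem{FGS3} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Compton scattering, Comm. Math. Phys. 252 (2004), 415--476.

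\bibitem{GLL} M. Griesemer, E. H. Lieb and M. Loss, Ground states in non-relativistic quantum electrodynamics, Invent. Math. 145 (2001), 557--595.

\bibitem{Hi} F. Hiroshima, Ground states of a model in nonrelativistic quantum electrodynamics. II, J. Math. Phys. 41 (2000), 661--674.

\bibitem{HJL} D. Hundertmark, M. Jex and M. Lange, Quantum systems at the brink: existence of bound states, critical potentials and dimensionality, arXiv:2107.14128.

\bibitem{PF} W. Pauli and M. Fierz, Zur Theorie der Emission langwelliger Lichtquanten, Nuovo Cimento 15 (1938), 167--188.

\bibitem{Pe1} D. B. Pearson, An example in potential scattering illustrating the breakdown of asymptotic completeness, Comm. Math. Phys. 40 (1975), 125--146.

\bibitem{Pe2} D. B. Pearson, Singular continuous measures in scattering theory, Comm. Math. Phys. 60 (1978), 13--36.

\bibitem{Sp} H. Spohn, Asymptotic completeness for Rayleigh scattering, J. Math. Phys. 38 (1997), 2281--2296.

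\bibitem{WW} V. Weisskopf and E. Wigner, Berechnung der nat\"urlichen Linienbreite auf Grund der Diracschen Lichttheorie, Z. Phys. 63 (1930), 54--73.

\bibitem{Ya1} D. R. Yafaev, On the violation of unitarity in time-dependent potential scattering, Soviet Math. Dokl. 19 (1978), 1517--1521.

\bibitem{Ya2} D. R. Yafaev, New channels of scattering for three-body quantum systems with long-range potentials, Duke Math. J. 82 (1996), 553--584.

\end{thebibliography}
\end{document}
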